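\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\K}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\db}{\overline\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{im}}
\begin{document}
\title[Elliptic operators on non-Galois coverings]{Elliptic operators on non-Galois coverings: a question of Atiyah}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Atiyah asked whether an elliptic operator of positive index on a closed manifold has a non-zero $L^2$ solution on every covering, Galois or not. We show that the answer is negative, even for the Cauchy--Riemann operator of a line bundle on a Riemann surface. It is also negative for the spin Dirac and Euler operators in dimension four and for the signature operator in dimension eight. In all these examples the lifted operator is invertible. We also give a counterexample on an amenable covering, where invertibility is impossible.
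\end{abstract}
\maketitle

\section{Introduction}

The $L^2$ index theorem of Atiyah \cite{At} has a consequence whose statement does not mention von Neumann algebras. If $D$ is an elliptic differential operator of positive index on a closed manifold, then on every Galois covering the lifted equation $\tilde Du=0$ has a non-zero square integrable solution. Atiyah asked whether this remains true for coverings which are not Galois. As Dodziuk records in \cite{Do}, Atiyah guessed that it does not, and that a counterexample would be hard to construct.

The results we know of go in the positive direction. Dodziuk \cite{Do} proved that every covering of a compact Riemann surface of genus greater than one carries a non-zero $L^2$ harmonic one-form; see also DeBaun \cite{DB}. This answers the question for the Euler operator of such a surface. On an amenable covering, zero always belongs to the spectrum of the lifted operator (see Roe \cite{Ro} and Polymerakis \cite{Po}), though this does not produce an $L^2$ solution. We are not aware of an earlier counterexample.

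We answer Atiyah's question in the negative, in two ways. First, each of the four classical operators (Cauchy--Riemann, spin Dirac, Euler and signature) can have positive index and yet become invertible on a covering. Second, $L^2$ solutions can be absent on an amenable covering of a surface, even one exhausted by compact domains with boundaries of constant length.

Two special cases are left undecided. Our examples for the signature operator start in dimension eight, and we do not know what happens in dimension four. Our amenable example is a system of Dirac type with a potential, and we do not know whether a holomorphic line bundle would suffice.

Section 2 contains two criteria for invertibility. Section 3 constructs the algebraic object behind all the examples, a $2\times1$ matrix over an integral group ring which is invertible in a permutation representation. The main theorem is stated in Section 4 and has four parts. Parts 1) and 2) follow from a single gluing argument in Section 5. Part 3), the amenable example, is deduced from this argument in Section 6. Part 4) is topological and is proved in Section 7, which can be read directly after Section 3.

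We close with some comments on the methods and their origins. Atiyah's argument needs a finite trace on the von Neumann algebra generated by the monodromy, and an invertible non-square matrix excludes such a trace. Rings containing such matrices go back to Leavitt \cite{Le} and Cuntz \cite{Cu}. The related fact that index densities can be cancelled on non-amenable spaces appears in Block--Weinberger \cite{BW} and Whyte \cite{Wh}. The difficulty here is that the operator must descend to a closed manifold, so we cannot alter it independently on different sheets. Section 5 belongs to the study of Dirac operators on connected sums, as in \cite{Ba,ADH}. Subsection 7.1 adapts the method by which Farber and Weinberger \cite{FW} disproved the zero-in-the-spectrum conjecture. Their examples are universal coverings, so the base necessarily has zero Euler characteristic and signature. Subsection 7.2 is an explicit instance of homology surgery in the spirit of \cite{CS}.

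\section{Definitions and Background}

Let $M$ be a closed connected Riemannian manifold with fundamental group $\pi$, and let $D$ be a symmetric first order elliptic operator on $M$. A unitary representation $\rho$ of $\pi$ on a Hilbert space $\HH$ defines a flat bundle and a twisted operator $D_\rho$.

If $\pi$ acts on a countable set $X$ and $\HH=\ell^2(X)$, then $D_\rho$ is the lift of $D$ to the covering $M_X$ with fibre $X$. The covering is complete, so this lift is essentially self-adjoint. We call it {\bf invertible} if $0$ is not in its spectrum. For a graded operator this means that the closure of $D^+_\rho$ maps its domain bijectively onto $L^2$. Invertibility on $M_X$ implies invertibility on each component, so we need not arrange that our actions are transitive.

Matrices over a group ring act on the left of column vectors, and $*$ denotes the transpose combined with $\gamma\mapsto\gamma^{-1}$. We write $H_*(M;\rho)$ for ordinary, {\bf unreduced} homology with local coefficients. It is computed by a finite complex of Hilbert spaces $\HH^{c_j}$. If this complex is exact then it has a bounded chain contraction. Its Hilbert space adjoint, which computes $H^*(M;\rho)$, is then exact as well.

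Fix a free ultrafilter $\omega$ on the natural numbers. Let $\HH^\omega$ be the Hilbert space of bounded sequences in $\HH$ modulo those tending to zero along $\omega$, and let $\rho^\omega$ be the induced representation. Bounded operators pass to $\HH^\omega$ with the same norms, and so do inverses and chain contractions. The next lemma is a form of Berberian's device \cite{Be}.

\begin{lemma}\label{ultra}
Let $\rho$ be a permutation representation. If $D_\rho$ is not invertible, then $D_{\rho^\omega}\psi=0$ has a non-zero smooth solution.
\end{lemma}

\begin{proof}
Choose unit vectors $\psi_k$ in the spectral subspaces of $D_\rho$ for the intervals $[-1/k,1/k]$. Local elliptic estimates and Sobolev inequalities hold for $\HH$-valued sections with the usual constants, as one sees by expanding in an orthonormal basis. Hence, in flat local trivialisations, the derivatives of $\psi_k$ of any given order are uniformly bounded, and $D_\rho\psi_k\to0$ uniformly. By Taylor's formula, $\psi(x)=(\psi_k(x))_k$ is a smooth $\HH^\omega$-valued solution. The functions $|\psi_k|^2$ are equicontinuous, so they converge uniformly along $\omega$. Thus $\|\psi\|=1$.
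\end{proof}

\begin{lemma}\label{hodge}
Let $\rho$ be a permutation representation with $H_*(M;\rho)=0$. Then $(d+d^*)_\rho$ is invertible for every metric on $M$.
\end{lemma}

\begin{proof}
The remarks above give $H^*(M;\rho^\omega)=0$. The Poincar\'e lemma holds for smooth forms with values in a Hilbert space, so this cohomology is computed by the smooth twisted de Rham complex. A smooth solution of $(d+d^*)_{\rho^\omega}\psi=0$ is closed and coclosed. It is therefore exact and coclosed, and so it is zero. Now apply Lemma \ref{ultra}.
\end{proof}

\section{An Invertible Non-Square Matrix}

Let $\Lambda=\Z/2*\Z/2*\Z/2$. The letters $s,s'$ will range over its three standard generators. The Cayley graph of $\Lambda$ is the $3$-regular tree, whose adjacency operator has norm $2\sqrt2$ \cite{Ke}. Thus the operator $\Delta=\sum_s(1-s)$ on $\ell^2(\Lambda)$ satisfies $\Delta\geq3-2\sqrt2>0$.

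Put $X=\Z\times\Lambda$ and $\HH=\ell^2(X)$. For $j=0,1,2,3$ let $U_j=j+4\Z$, and let $\epsilon(j)\in\{0,1\}$ be the parity of $j$. Define a permutation $s_j$ of $X$ by
\[
s_j(n,w)=(n,sw)\ \text{ if } n\in U_j,\qquad s_j(n,w)=(n,w)\ \text{ otherwise.}
\]
Choose a permutation $t_j$ of $\Z$ carrying $U_j$ onto $\epsilon(j)+2\Z$, and let it act on the first coordinate of $X$. These permutations satisfy
\begin{equation}\label{rel}
s_j^2=1,\qquad s_is'_j=s'_js_i\ \ (i\neq j),\qquad t_js_jt_j^{-1}=s_{\epsilon(j)}s_{\epsilon(j)+2}.
\end{equation}
Let $G$ be the finitely presented group with the sixteen generators $s_j,t_j$ and the relations (\ref{rel}). Let $\rho$ be its representation on $\HH$. Over $\Z[G]$ define
\[
\Delta_j=\sum_s(1-s_j),\qquad b=\sum_{j=0}^3\Delta_j,\qquad
a=\begin{pmatrix}a_0\\a_1\end{pmatrix}
=\begin{pmatrix}t_0\Delta_0+t_1\Delta_1\\ t_2\Delta_2+t_3\Delta_3\end{pmatrix}.
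\]
For $i\ne j$ the elements $(1-s_i)(1-s'_j)/4$ are self-adjoint idempotents of $\Q[G]$. We call them the {\bf null projections}, and write $I$ for the two-sided ideal they generate.

\begin{lemma}\label{matrix}
(1) The operator $\rho(b)$ is positive and invertible, the operator $\rho(a):\HH\to\HH^2$ is invertible, and $\rho(a)^*\rho(a)=\rho(b)^2$.

(2) We have $\rho(q)=0$ for every null projection $q$, and $a^*a-b^2\in I$.
\end{lemma}

\begin{proof}
(1) On $\ell^2(\Z)\otimes\ell^2(\Lambda)$ we have $\rho(\Delta_j)=1_{U_j}\otimes\Delta$, so $\rho(b)=1\otimes\Delta$. The maps $t_0,t_1$ together send $U_0\cup U_1$ bijectively onto $\Z$, and $t_2,t_3$ do the same for $U_2\cup U_3$. Hence $\rho(a)=u\otimes\Delta$ for a unitary $u:\ell^2(\Z)\to\ell^2(\Z)^2$.

(2) The permutations $s_i$ and $s'_j$ have disjoint supports, so $\rho(q)=0$. Modulo $I$ we have $\Delta_i\Delta_j\equiv0$ for $i\neq j$, and therefore $b^2\equiv\sum\Delta_j^2$. The identity
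\[
1-xy=(1-x)+(1-y)-(1-x)(1-y)
\]
and (\ref{rel}) give $t_j\Delta_jt_j^{-1}\equiv\Delta_{\epsilon(j)}+\Delta_{\epsilon(j)+2}$. So for $j=0,2$,
\[
\Delta_jt_j^{-1}t_{j+1}\Delta_{j+1}\equiv t_j^{-1}(\Delta_0+\Delta_2)(\Delta_1+\Delta_3)t_{j+1}\equiv0.
\]
These elements and their adjoints are the cross terms of $a^*a$. Thus $a^*a\equiv\sum\Delta_j^2$ as well.
\end{proof}

Sections 5 and 6 use only the invertibility of $\rho(a)$. The identity in (2) is needed for the signature operator.

\section{Statement of the Main Result}

In the following theorem all coverings are connected, and $L^2$ spaces are defined by metrics lifted from the base.

\begin{thm}\label{main}
1) For every $g\geq14$ there are a compact Riemann surface $\Sigma$ of genus $g$, a holomorphic line bundle $L$ of degree $g$, and a covering of $\Sigma$ on which $\db_L$ is invertible. In particular $\Ind(\db_L)=1$, but the lift of $L$ has no non-zero $L^2$ holomorphic section.

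2) There is a closed Riemannian spin $4$-manifold with $\hat A$-genus $2$ which has a covering on which the Dirac operator is invertible.

3) On a closed surface of genus $16$ there is an operator of Dirac type and index $1$ which has no non-zero $L^2$ solution on some amenable covering. This covering is non-compact and is exhausted by compact subsurfaces whose boundaries all have the same length.

4) There are a closed oriented $4$-manifold of Euler characteristic $2$, and a closed oriented $8$-manifold of signature $224$, each having a covering on which the Hodge Laplacian is invertible in all degrees. This holds for every metric on the base.
\end{thm}

Each of these coverings is infinite, since the index is multiplicative in finite coverings. By Atiyah's theorem none of them is Galois.

\begin{cor}\label{dims}
Atiyah's question has a negative answer for the Euler operator in every even dimension at least $4$, for the spin Dirac operator in every dimension $4k\geq4$, and for the signature operator in every dimension $4k\geq8$.
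\end{cor}

\begin{proof}
Take products with copies of $S^2$, of a K3 surface and of $\mathbf{CP}^2$ respectively. The index remains positive. The square of the product operator is the sum of the squares of the operators on the factors, so its lift remains bounded below.
\end{proof}

{\bf Remark.} By Dodziuk's theorem, dimension $4$ is the smallest possible for the Euler operator on oriented manifolds. Dimension $2$ is the smallest possible for any operator, because every covering of a circle is Galois.

\section{Dirac Operators on Connected Sums}

In this section we join copies of a fixed manifold by thin necks, one neck for each term of a given matrix. The interaction of harmonic spinors through the necks reproduces the matrix to leading order.

\subsection{Gluing by Inversion}

Let $P$ be a closed connected Riemannian spin manifold of even dimension $n$, and let $E$ be a Hermitian line bundle on $P$ with a unitary connection. Write $D_P$ for the Dirac operator twisted by $E$, and $\NN$ for its kernel. We make two assumptions.

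(P1) Some open set $O\subset P$ is isometric to a Euclidean ball, and the connection on $E$ is trivial over $O$.

(P2) The space $\NN$ is non-zero and consists of positive spinors. There is a function $m\geq0$ on $P$ such that $\ip{h(p)}{k(p)}=m(p)\ip hk_{L^2}$ for all $h,k\in\NN$.

By unique continuation, $m$ is positive on a non-empty open subset of $O$.

A {\bf labelled graph} is a finite connected bipartite graph, with multiple edges allowed, in which each edge $e$ carries a real number $c_e\ne0$ and a permutation $\sigma_e$ of $X$. The edge $e$ joins a black vertex $i(e)$ to a white vertex $j(e)$. If there are $n_b$ black and $n_w$ white vertices, the graph defines an operator
\[
A:\HH^{n_b}\to\HH^{n_w},\qquad (A\xi)_j=\sum_{j(e)=j}c_e\sigma_e\xi_{i(e)}.
\]

Choose distinct points $p_e\in O$ with $m(p_e)>0$. After rescaling the metric, the balls of radius $3$ about them are disjoint and lie in $O$. On each ball we use the Euclidean coordinate $x$ centred at $p_e$, and a parallel trivialisation of the spinors. For small $\delta>0$ define $\delta_e>0$ by
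\begin{equation}\label{radius}
\delta_e^{\,n-1}m(p_e)=\delta^{n-1}|c_e|.
\end{equation}

Take a copy $P_v$ of $P$ for each vertex $v$, with the orientation reversed if $v$ is white. On the white copies we use the same spinor bundle, with the chiralities exchanged. For each edge $e$, remove the ball $|x|\leq\delta_e^2/3$ about $p_e$ from $P_{i(e)}$ and from $P_{j(e)}$. Identify the two annuli $\delta_e^2/3<|x|<3$ by the inversion $x\mapsto\delta_e^2x/|x|^2$. The result is a closed connected oriented manifold $M_\delta$ with a conformal structure, and we fix a metric in this conformal class. The bundles $E$ are glued by their trivialisations. The covering $M_{\delta,X}$ is obtained from the sheets $P_v\times\{z\}$, $z\in X$, by joining $(i(e),z)$ to $(j(e),\sigma_ez)$ along the neck $e$.

Harmonic spinors are conformally invariant when given the weight $(n-1)/2$ \cite{Hi}. For the inversion this is expressed by the Kelvin transform \cite{GM}
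\[
(K_e\psi)(x)=\delta_e^{\,n-1}\,\frac{x}{|x|^n}\cdot\psi\Big(\frac{\delta_e^2x}{|x|^2}\Big),
\]
where the dot is Clifford multiplication. It preserves solutions of the flat Dirac equation and satisfies $K_e^2=-1$.

The inversion extends to a conformal map of the sphere, so it has two lifts to the spin structures. They act as $\pm K_e$, up to a constant of modulus one which is independent of $e$ and which we absorb into the spinors on the white copies. Give $M_\delta$ the spin structure obtained by choosing the sign $\sgn(c_e)$ on the neck $e$, and let $D$ be its Dirac operator twisted by $E$.

A solution of the Dirac equation with coefficients in $\ell^2(X)$ is then a family of $\HH$-valued harmonic spinors $\psi_v$ on the punctured copies $P_v$, such that on each annulus
\begin{equation}\label{match}
\psi_{j(e)}=\sgn(c_e)\,\sigma_eK_e\psi_{i(e)}.
\end{equation}
The same description holds with $\HH^\omega$ in place of $\HH$.

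\subsection{Reduction to the Matrix}

\begin{prop}\label{glue}
If $A$ is invertible, then the lift of $D$ to $M_{\delta,X}$ is invertible for all sufficiently small $\delta$.
\end{prop}

\begin{proof}
By Lemma \ref{ultra} it suffices to show that every $\HH^\omega$-valued solution of (\ref{match}) is zero. On $\HH^\omega$ the $\sigma_e$ are still unitary and $A$ is still invertible. Constants below are independent of $\delta$ and of the solution.

The Cauchy formula for the flat Dirac operator splits $\psi_v$ on the annulus of $e$ as $\psi^r_{v,e}+\psi^s_{v,e}$. The regular part $\psi^r_{v,e}$ is a solution on $|x|<3$. The singular part $\psi^s_{v,e}$ is a solution on $|x|>\delta_e^2/3$ and is $O(|x|^{1-n})$ at infinity. The splitting is unique by Liouville's theorem. The transform $K_e$ exchanges the two kinds of solution, since a bounded solution extends across a point. Thus (\ref{match}) gives, for $i=i(e)$ and $j=j(e)$,
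\begin{equation}\label{sing}
\psi^s_{j,e}=\sgn(c_e)\sigma_eK_e\psi^r_{i,e},\qquad
\psi^s_{i,e}=-\sgn(c_e)\sigma_e^{-1}K_e\psi^r_{j,e}.
\end{equation}

Let $\chi_e$ be a radial cut-off function about $p_e$, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. Put
\[
\phi_v=\psi_v-\sum_{e\ni v}\chi_e\psi^s_{v,e}.
\]
On the unit ball about $p_e$ this agrees with $\psi^r_{v,e}$. Hence $\phi_v$ extends smoothly to all of $P$, and
\begin{equation}\label{eq}
D_P\phi_v=-\sum_{e\ni v}\nabla\chi_e\cdot\psi^s_{v,e}.
\end{equation}

Write $\|\phi\|^2=\sum_v\|\phi_v\|^2_{L^2(P)}$. For $e\ni v$, the components of $\phi_v$ are harmonic functions on the unit ball about $p_e$. Therefore $|\phi_v(p_e)|\leq C\|\phi\|$, and $|\phi_v(y)-\phi_v(p_e)|\leq C|y|\,\|\phi\|$ for $|y|\leq1/2$. By (\ref{sing}), on $1\leq|x|\leq2$,
\begin{equation}\label{lead}
\psi^s_{j,e}(x)=\sgn(c_e)\delta_e^{\,n-1}\frac{x}{|x|^n}\cdot\sigma_e\phi_i(p_e)+O(\delta^{n+1}\|\phi\|),
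\end{equation}
and similarly for $\psi^s_{i,e}$. In particular $\|D_P\phi_v\|\leq C\delta^{n-1}\|\phi\|$.

Let $h_v$ be the orthogonal projection of $\phi_v$ onto $\NN\otimes\HH^\omega$. Since $D_P$ is bounded below on $\NN^\perp$, and $\phi_v-h_v$ is harmonic on the unit balls,
\begin{equation}\label{proj}
\|\phi_v-h_v\|+\sum_{e\ni v}|\phi_v(p_e)-h_v(p_e)|\leq C\delta^{n-1}\|\phi\|.
\end{equation}

Now let $k\in\NN\otimes\HH^\omega$ and let $\xi$ be a constant $\HH^\omega$-valued spinor. With $r=|x|$ we have $\nabla\chi_e\cdot x\cdot\xi=-r\chi_e'(r)\xi$. The mean value property of $k$ gives
\[
\int\Big\langle\nabla\chi_e\cdot\frac{x}{|x|^n}\cdot\xi,\ k\Big\rangle\,dx
=\operatorname{vol}(S^{n-1})\,\ip{\xi}{k(p_e)}.
\]
Pair (\ref{eq}) with $k$ at a white vertex $j$. The left side gives zero. Using (\ref{lead}), (\ref{proj}) and $2n-2\geq n$, we obtain
\[
\sum_{j(e)=j}\sgn(c_e)\delta_e^{\,n-1}\ip{\sigma_eh_{i(e)}(p_e)}{k(p_e)}
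=O(\delta^n\|\phi\|\,\|k\|).
\]
Let $h_b$ and $h_w$ collect the $h_v$ at the black and white vertices. By (P2) and (\ref{radius}), the left side is $\delta^{n-1}\ip{((1\otimes A)h_b)_j}{k}$. Hence
\[
\|(1\otimes A)h_b\|\leq C\delta\|\phi\|.
\]
The same calculation at the black vertices gives $\|(1\otimes A^*)h_w\|\leq C\delta\|\phi\|$.

Both $A$ and $A^*$ are bounded below. Together with (\ref{proj}) this yields $\|\phi\|\leq C\delta\|\phi\|$, so $\phi=0$ for small $\delta$. Then all the regular parts vanish. By (\ref{sing}) so do the singular parts, and $\psi=0$.
\end{proof}

\subsection{Spheres and K3 Surfaces}\label{models}

Each of $a_0,a_1$ is a sum of eight multiples of group elements. So $A=\rho(a)^*$ is the operator of a labelled graph with two black vertices, one white vertex and sixteen edges. Its first Betti number is $14$, and $A$ is invertible by Lemma \ref{matrix}. We may add further edges with arbitrary permutations. If their coefficients are small enough, $A$ remains invertible.

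{\it Proof of part 1) of Theorem \ref{main}.}
Let $P=S^2$, with a metric which is flat on a disc. Let $E$ have degree one, with a connection which is trivial on that disc. Up to a constant, $D_P^+$ is the Cauchy--Riemann operator of $K_P^{1/2}\otimes E$, which is holomorphically trivial. Its kernel is one-dimensional and its cokernel is zero, so (P1) and (P2) hold.

Add $g-14$ edges to the graph. Then $\Sigma=M_\delta$ is a Riemann surface of genus $g$. The glued bundle $E$ has degree $2-1=1$, since the white sphere has the opposite orientation. Thus $D^+$ is, up to a constant, the Cauchy--Riemann operator of the line bundle $L=K_\Sigma^{1/2}\otimes E$, of degree $g$. Apply Proposition \ref{glue} and take a component of the covering. \qed

{\it Proof of part 2).}
Let $P$ be a K3 surface and let $E$ be trivial. For a Ricci-flat metric the harmonic spinors are parallel, and they form a two-dimensional space of positive spinors \cite{Hi}. Injectivity of $D_P^-$ persists under $C^1$-small changes of the metric. By cutting off in normal coordinates, we can make such a change so that the metric is flat near a point. The index is $2$, so $\NN$ is still two-dimensional and positive.

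The space $\NN$ is invariant under the quaternionic structure $J$ of the spinor bundle. For a unit vector $h\in\NN$, the spinors $h$ and $Jh$ are pointwise orthogonal and of equal length. This proves (P2) with $m=|h|^2$.

The manifold $M_\delta$ is a connected sum of two copies of $P$, one oppositely oriented copy, and copies of $S^1\times S^3$. Its $\hat A$-genus is $2+2-2=2$, and Proposition \ref{glue} applies. \qed

\section{Amenable Coverings}

We now prove part 3). Here no lower bound for the lifted operator is possible. We remove the kernel on a dense set of coverings, and then pass to an amenable one by Baire's theorem.

\subsection{Finite Modifications}

Identify the countable set $X$ with $\Z$. To the graph of Subsection \ref{models} add two edges with small coefficients from the first black vertex to the white vertex. Label them by the identity and by the shift $z\mapsto z+1$. As above we obtain a surface $\Sigma$ of genus $16$ and a line bundle $L$ of index $1$, with $\db_L$ invertible on the associated covering. We fix $\Sigma$ and $L$ from now on.

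Let $\Omega=\operatorname{Sym}(\Z)^{16}$, with the topology of pointwise convergence. It is a Polish space. Using $\sigma\in\Omega$ to relabel the sixteen original edges gives a covering $\Sigma_\sigma$. The two added edges ensure that it is connected. Let $\sigma^0$ be the original labelling. Let $\Omega_0$ consist of those $\sigma$ whose entries differ from those of $\sigma^0$ at only finitely many points. This set is countable and dense.

Let $\NN_\sigma$ be the space of $L^2$ holomorphic sections of $L^{\oplus18}$ on $\Sigma_\sigma$.

\begin{lemma}\label{findim}
If $\sigma\in\Omega_0$, then $\NN_\sigma$ is finite-dimensional.
\end{lemma}

\begin{proof}
After finitely many necks are removed, $\Sigma_\sigma$ and $\Sigma_{\sigma^0}$ are isomorphic over $\Sigma$. Let $\chi$ be a compactly supported cut-off equal to $1$ near these necks. For $u\in\NN_\sigma$ we may regard $(1-\chi)u$ as a section on $\Sigma_{\sigma^0}$. Invertibility there gives $\|(1-\chi)u\|\leq C\|u\,\db\chi\|$. Thus $\|u\|$ is controlled by the $L^2$ norm of $u$ on a fixed compact set. By Montel's theorem the unit ball of $\NN_\sigma$ is compact.
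\end{proof}

\subsection{Choosing the Potential}

Fix a holomorphic line bundle $F$ of degree $32$ on $\Sigma$. It has index $17$. For $V$ in the Fr\'echet space $\VV=C^\infty(\Sigma;\operatorname{Hom}(L^{\oplus18},F))$ define
\[
T_V(u,v)=(\db u,\ Vu+\db_F^{\,*}v),
\]
where $u$ is a section of $L^{\oplus18}$ and $v$ is an $F$-valued $(0,1)$-form. Up to a constant factor this is an operator of Dirac type, and its index is $18-17=1$.

Both $F$ and $F(-p)$, for $p\in\Sigma$, have degree greater than $\deg K_\Sigma=30$. The Bochner--Kodaira inequality is unaffected by a flat unitary twist. It shows that, for either bundle and any closed invariant subspace $\K\subset\ell^2(\Z)$, the $\K$-twisted operator $\db^{\,*}$ is bounded below. The twisted $\db$ is therefore onto. Surjectivity for $F(-p)$ implies in the usual way that evaluation at $p$ maps the holomorphic sections of $F\otimes\K$ onto $F_p\otimes\K$.

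Let $\Pi$ be the orthogonal projection onto the $L^2$ holomorphic sections of $F$ on $\Sigma_\sigma$.

\begin{lemma}\label{polar}
If $0\ne u\in\NN_\sigma$, then the space $\{\Pi Vu:V\in\VV\}$ is infinite-dimensional.
\end{lemma}

\begin{proof}
Trivialise $L$ and $F$ holomorphically over the universal covering disc of $\Sigma$. Holomorphic $L^2$ sections on $\Sigma_\sigma$ become $\ell^2(\Z)$-valued holomorphic functions on the disc, equivariant up to scalar factors.

Let $u_0$ be a non-zero one of the eighteen components of $u$, and let $\K$ be the closed span of its values. This is a non-zero invariant subspace of $\ell^2(\Z)$. The action on $\Z$ is transitive, so the diagonal entries of the projection onto $\K$ are all equal. Hence $\K$ is infinite-dimensional. By the preceding remarks, so is the space of holomorphic sections of $F\otimes\K$.

It suffices to show that no non-zero such section $w$ is orthogonal to all the $Vu$. Suppose $w$ is orthogonal to them. Taking $V$ supported in a small disc, we find that $\ip{u_0(z)}{w(z)}=0$ on an open set. The function $\ip{u_0(z)}{w(z')}$ is holomorphic in one variable and antiholomorphic in the other. Since it vanishes on an open part of the diagonal, it vanishes identically. Thus every value of $w$ is orthogonal to $\K$, and $w=0$.
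\end{proof}

The next step is a generic vanishing argument of a familiar kind; compare \cite{An}.

\begin{lemma}\label{generic}
There is a $V\in\VV$ such that $T_V$ has no non-zero $L^2$ solution on $\Sigma_\sigma$ for any $\sigma\in\Omega_0$.
\end{lemma}

\begin{proof}
Fix $\sigma\in\Omega_0$ and put $\Theta_Vu=\Pi Vu$ for $u$ in the finite-dimensional space $\NN_\sigma$. Choose $V_0$ so that $\Theta_{V_0}$ has maximal rank. Suppose that $\Theta_{V_0}u=0$ with $u\neq0$. Lemma \ref{polar} provides $V$ with $\Theta_Vu\notin\im\Theta_{V_0}$. Then $\Theta_{V_0+tV}$ has larger rank for small $t\ne0$, a contradiction. So $\Theta_{V_0}$ is injective.

On each real line through $V_0$, the determinant $\det(\Theta_V^*\Theta_V)$ is a non-zero polynomial. Hence $\Theta_V$ is injective for an open dense set of $V$. By Baire's theorem, one $V$ has this property for all $\sigma\in\Omega_0$.

Let $(u,v)$ be an $L^2$ solution of $T_V(u,v)=0$ on such a covering. Then $u\in\NN_\sigma$. Also $Vu=-\db_F^{\,*}v$, so completeness gives $\Pi Vu=0$. Thus $u=0$. Finally $v=0$, because $\db_F^{\,*}$ is bounded below.
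\end{proof}

\subsection{Choosing the Covering}

{\it Proof of part 3) of Theorem \ref{main}.}
Fix $V$ as in Lemma \ref{generic}. Cut $\Sigma$ along the circles $|x|=\delta_e$ into three pieces. Every $\Sigma_\sigma$ is assembled from the same copies of these pieces, indexed by $\Z$. This identifies the $L^2$ spaces for different $\sigma$.

Let $(f_i)$ be a dense sequence in the common $L^2$ space of pairs $(u,v)$. Let $\Omega_{i,k}$ be the set of $\sigma$ for which
\[
\|T_V^*\phi-f_i\|<1/k
\]
for some smooth compactly supported $\phi$ on $\Sigma_\sigma$. The $L^2$ kernel of $T_V$ is the orthogonal complement of $T_V^*C_c^\infty$. It therefore vanishes exactly when $\sigma$ belongs to every $\Omega_{i,k}$.

A given $\phi$ meets only finitely many pieces. It remains smooth, with the same $T_V^*\phi$, on any covering in which those pieces are glued to their neighbours in the same way. Hence $\Omega_{i,k}$ is open. It is dense because it contains $\Omega_0$.

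Let $\Omega'_k$ consist of those $\sigma$ whose sixteen entries all preserve $\{-l,\dots,l\}$ for some $l\geq k$. This set is open. It is dense, since a finite partial injection of $\Z$ extends to a permutation of any sufficiently large such interval.

Choose $\sigma$ in the intersection of all the $\Omega_{i,k}$ and $\Omega'_k$. Then $T_V$ has no non-zero $L^2$ solution on $\Sigma_\sigma$. For infinitely many $l$, the pieces indexed by $\{-l,\dots,l\}$ form a compact subsurface bounded by exactly two lifts of the circle labelled by the shift. These subsurfaces exhaust $\Sigma_\sigma$, their areas tend to infinity, and their boundaries have constant length. In particular the covering is amenable. \qed

{\bf Remark.} Lift a non-zero solution from $\Sigma$ and cut it off on these subsurfaces. This shows that $T_V$ is not bounded below on $\Sigma_\sigma$, in agreement with \cite{Ro,Po}.

\section{The Euler and Signature Operators}

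By Lemma \ref{hodge}, part 4) follows once we construct manifolds with the stated invariants whose homology vanishes in some permutation representation.

\subsection{The Euler Characteristic}\label{euler}

Put $k=16$, and let $\Phi$ be the free group on the $k$ generators of $G$. The group $\Gamma=\Phi\times\Phi$ acts on $X\times X$. Denote the generators of its two factors by $x_i$ and $y_j$, and its representation on $\HH'=\ell^2(X\times X)$ by $\rho'$. Let $B$ be the norm closure of $\rho'(\Q[\Gamma])$, a real Banach algebra.

Define rows $\alpha,\beta$ by $\alpha_i=x_i-1$ and $\beta_j=y_j-1$. The row $\partial=(\alpha,\beta)$ is the boundary map of the Cayley graph of $\Gamma$.

\begin{lemma}\label{resolution}
There is a $2k\times2k$ matrix $T$ over $\Z[\Gamma]$ such that $\partial T=0$ and
\[
0\longrightarrow(\HH')^{2k}\xrightarrow{\ \rho'(T)\ }(\HH')^{2k}\xrightarrow{\ \rho'(\partial)\ }\HH'\longrightarrow0
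\]
is exact.
\end{lemma}

\begin{proof}
Regard $a$ and $b$ as defined over the first factor of $\Gamma$. By Lemma \ref{matrix} and polynomial approximation, $b$ is invertible in $B$. Then $a$ is invertible over $B$, with inverse $b^{-2}a^*$. Hence $B\cong B^2$ as right modules.

Since $b$ lies in the augmentation ideal, $b=\alpha c$ for a column $c$ over $\Z[\Phi]$. So $\alpha'=cb^{-1}$ is a right inverse of $\alpha$. The second factor gives a right inverse $\beta'$ of $\beta$ in the same way. The entries of $\alpha,\alpha'$ commute with those of $\beta,\beta'$.

Let $Z\subset B^k\oplus B^k$ be the kernel of $\partial$. The map $(u,v)\mapsto(u+\alpha'\beta v,v)$ identifies $Z$ with $\ker\alpha\oplus B^k$. Since $\ker\alpha\oplus B\cong B^k$, we obtain
\[
Z\cong B^{2k-1}\cong B^{2k}.
\]
Let $T_0$ be a matrix whose $2k$ columns form a basis of $Z$, and let $\kappa$ be the column $(\alpha',0)$. Then $\partial\kappa=1$, and the $2k\times(2k+1)$ matrix $(T_0,\kappa)$ is invertible over $B$.

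We claim that $Z$ is generated by the columns $r_{ij}=(e_i\beta_j,-e_j\alpha_i)$, where $(e_i)$ is the standard basis of $B^k$. If $(u,v)\in Z$, then $(u,v)+\sum r_{ij}\alpha'_iv_j$ has the form $(u',0)$ with $\alpha u'=0$. Moreover $(u',0)=\sum r_{ij}\beta'_ju'_i$. This proves the claim.

The $r_{ij}$ are cycles over $\Z[\Gamma]$. So $T_0$ is a norm limit of images of matrices $T$ over $\Q[\Gamma]$ with $\partial T=0$. Invertibility is an open condition, so $(T,\kappa)$ is invertible for one of them. Multiplying by an integer, we may assume that $T$ is integral. Every vector in $(\HH')^{2k}$ is now uniquely of the form $T\xi+\kappa\eta$, and its image under $\partial$ is $\eta$. Exactness follows.
\end{proof}

Each column of $T$ is a finite integral $1$-cycle in the Cayley graph of $\Gamma$. The graph is connected, so this cycle is carried by a closed edge path at the identity. Such a path is a word in the $x_i,y_j$ which is trivial in $\Gamma$.

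Attach $2k$ two-handles to the boundary connected sum of $2k$ copies of $S^1\times D^4$, along disjoint circles representing these words. We obtain a compact oriented $5$-manifold $N$ with $\chi(N)=1$ and a homomorphism $\pi_1(N)\to\Gamma$. Its handle chain complex with coefficients in $\rho'$ is the complex of Lemma \ref{resolution}. Thus $H_*(N;\rho')=0$, and hence $H^*(N;\rho')=0$.

By Poincar\'e--Lefschetz duality, $H_*(N,\partial N;\rho')=0$. The connected $4$-manifold $M_E=\partial N$ therefore satisfies
\[
H_*(M_E;\rho')=0,\qquad\chi(M_E)=2\chi(N)=2.
\]
This proves the first assertion of part 4).

\subsection{The Signature}

Surgery requires intersection numbers to vanish exactly in the group ring, so approximation is no longer enough. We use part (2) of Lemma \ref{matrix} instead. Let $H=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

\begin{lemma}\label{isotropic}
For some $l\geq0$ and $Q_0=\operatorname{diag}(1,1,-1)\oplus H^{\oplus l}$, there is a matrix $T$ over $\Q[G]$ such that $T^*Q_0T=0$ and
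\[
0\longrightarrow\HH^{l+1}\xrightarrow{\ \rho(T)\ }\HH^{2l+3}\xrightarrow{\ \rho(T^*Q_0)\ }\HH^{l+1}\longrightarrow0
\]
is exact.
\end{lemma}

\begin{proof}
The element $a^*a-b^2$ is self-adjoint and belongs to $I$. We can therefore write
\[
a^*a-b^2=\sum_{i=1}^l(u_i^*q_iv_i+v_i^*q_iu_i)
\]
with null projections $q_i$ and $u_i,v_i\in\Q[G]$.

Let $z_0$ be the column with entries $(a_0,a_1,b)$ in the first three places and $(q_iu_i,-q_iv_i)$ in the $i$-th copy of $H$. For $1\leq i\leq l$, let $z_i$ have entries $(1-q_i,0)$ in the $i$-th copy of $H$ and zeros elsewhere. The displayed identity says that $z_0^*Q_0z_0=0$. Also $z_i^*Q_0z_0=-(1-q_i)q_iv_i=0$, and $z_i^*Q_0z_j=0$ for $i,j\geq1$. So $T=(z_0,\dots,z_l)$ satisfies $T^*Q_0T=0$.

Since $\rho(q_i)=0$, the sequence is the direct sum of $l$ split sequences $\HH\to\HH^2\to\HH$ and the sequence with maps
\[
\xi\mapsto(\rho(a)\xi,\rho(b)\xi),\qquad(\eta,\zeta)\mapsto\rho(a)^*\eta-\rho(b)\zeta.
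\]
The first map is injective and the second is onto. If $(\eta,\rho(b)\xi)$ is in the kernel of the second, then $\rho(a)^*\eta=\rho(b)^2\xi=\rho(a)^*\rho(a)\xi$. Hence $\eta=\rho(a)\xi$.
\end{proof}

Let $M_G$ be a closed oriented $4$-manifold with fundamental group $G$, and put $M_0=M_G\times M_E$. Its fundamental group $\pi=G\times\pi_1(M_E)$ acts on $X^3$. Write $\rho''=\rho\otimes\rho'$ for the representation on $\K=\ell^2(X^3)$. A bounded contraction of the chain complex of $M_E$ gives one for the product, so $H_*(M_0;\rho'')=0$. The signature of $M_0$ is zero, since $M_E$ bounds.

There is a closed smooth $3$-connected $8$-manifold $W$, parallelisable away from a point, whose intersection form is the sum of $28$ copies of $E_8$. It is obtained by capping off a boundary connected sum of $28$ Milnor plumbings \cite{KM}. Over $\Q$ this form is the standard positive form of rank $224$. With $\overline W$ denoting the opposite orientation, put
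\[
M_1=M_0\,\#\,W\,\#\,W\,\#\,\overline W\,\#\,224\,l\,(S^4\times S^4).
\]
Its signature is $224$.

Let $Q$ be the intersection matrix of the summands added to $M_0$, and let $R$ be its size. Their $4$-spheres generate a free submodule $\Z[\pi]^R$ of $\pi_4(M_1)$, with equivariant intersection form $\lambda(x,y)=x^*Qy$. The homology $H_*(M_1;\rho'')$ is $\K^R$, concentrated in degree $4$.

Over $\Q$ the matrix $Q$ is congruent to $Q_0^{\oplus224}$. Take $224$ copies of the matrix in Lemma \ref{isotropic}, change basis, and clear denominators. With $r=224(l+1)$ we obtain an $R\times r$ matrix $T$ over $\Z[G]\subset\Z[\pi]$ such that $T^*QT=0$ and
\begin{equation}\label{lag}
0\longrightarrow\K^r\xrightarrow{\ T\ }\K^R\xrightarrow{\ T^*Q\ }\K^r\longrightarrow0
\end{equation}
is exact.

The tangent bundle of $M_1$ is stably trivial on each generating sphere, and hence on each sphere representing a column of $T$. By the immersion theorem \cite{Hs}, each column is represented by an immersed sphere with trivial normal bundle.

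We now use \cite[Theorem 5.2]{Wa}. For such a sphere $x$ in an oriented $8$-manifold, the self-intersection invariant $\mu(x)$ lies in $\Z[\pi]/\{\nu-\nu^*\}$ and satisfies $\lambda(x,x)=\mu(x)+\mu(x)^*$. If $\mu(x)=0$, then $x$ is regularly homotopic to an embedding. The map $\mu\mapsto\mu+\mu^*$ is injective on this quotient, as one checks on each set $\{\gamma,\gamma^{-1}\}$. Thus $T^*QT=0$ makes all the self-intersections and mutual intersections vanish. The Whitney trick then represents the columns of $T$ by $r$ disjoint embeddings of $S^4\times D^4$.

Let $M^\circ$ be the complement of their interiors, and let $M_2$ be the result of surgery on them. It has fundamental group $\pi$. It is oriented cobordant to $M_1$, so its signature is $224$.

\begin{lemma}
We have $H_*(M_2;\rho'')=0$.
\end{lemma}

\begin{proof}
We omit the coefficients. By excision, $H_j(M_1,M^\circ)$ is $\K^r$ for $j=4,8$ and is zero otherwise. The map $H_4(M_1)\to H_4(M_1,M^\circ)$ is intersection with the chosen spheres. It is therefore $T^*Q$, which is onto. The exact sequence of the pair and (\ref{lag}) show that $H_j(M^\circ)=0$ for $j\neq4,7$, and that
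\[
H_4(M^\circ)=\ker(T^*Q)=\im T.
\]
They also show that the fundamental classes of the $r$ boundary components define an isomorphism $\K^r\to H_7(M^\circ)$.

Similarly, $H_j(M_2,M^\circ)$ is $\K^r$ for $j=5,8$ and is zero otherwise. The boundary map into $H_4(M^\circ)$ is given by parallel copies of the chosen spheres. It is thus the isomorphism $T:\K^r\to\im T$. The boundary map into $H_7(M^\circ)$ is, up to sign, the isomorphism found above. The exact sequence of $(M_2,M^\circ)$ gives the result.
\end{proof}

Lemma \ref{hodge}, applied to $M_2$, proves the second assertion of part 4). This completes the proof of Theorem \ref{main}.

\end{document}
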